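\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ER}{\mathcal{E}^{\R}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\OH}{\mathbb{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\DC}{\mathrm{D}}
\newcommand{\shc}{\mathcal{C}}
\newcommand{\shg}{\mathcal{G}}
\newcommand{\shs}{\mathcal{S}}
\newcommand{\sht}{\mathcal{T}}
\newcommand{\rsect}{R\Gamma}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\renewcommand{\hom}{\operatorname{\mathcal{H}om}}
\newcommand{\Rhom}{\operatorname{R\mathcal{H}om}}
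\newcommand{\MS}{\operatorname{SS}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cl}{\colon}
\newcommand{\isoto}{\xrightarrow{\sim}}

\begin{document}
\title{Microlocal operators and real Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a complex contact manifold, the Riemann--Hilbert correspondence of C\^ot\'e, Kuo, Nadler and Shende describes perverse microsheaves as modules over Kashiwara's quantization. Their supports are complex analytic. Kapustin, Witten and Gukov predicted that real Lagrangian branes are also modules over the quantization, by means of a ``canonical coisotropic brane''.

We construct this brane as a microsheaf and prove the prediction in the following form: constructible microsheaves with real Legendrian support are anti-equivalent to the perfect complexes over holomorphic microlocal operators which have such a support. The proof uses holomorphic functions with values in a Hilbert space, a resolution by exponential series, and a microlocal finiteness theorem.
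\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a complex manifold. Its cotangent bundle carries the ring $\E_X$ of microdifferential operators and the larger ring $\ER_X$ of holomorphic microlocal operators \cite{SKK73}. Every complex of sheaves $F$ on $X$ gives a complex $\mu hom(F,\O_X)$ on which $\ER_X$ acts \cite{KS90}. This action was lifted to the derived category of modules in \cite{KSIW06}, and in \cite{G11} for the tempered version. On perverse sheaves the tempered version leads to the microlocal Riemann--Hilbert correspondence of \cite{A94,W05}.

Both sides of this correspondence exist on any complex contact manifold $\X$. Kashiwara glued the rings $\E_X$ into an algebroid \cite{K96}, and Nadler and Shende defined microsheaves on real contact manifolds \cite{NS20}. C\^ot\'e, Kuo, Nadler and Shende proved that perverse microsheaves on $\X$ are equivalent to regular holonomic modules over the algebroid \cite{CKNS22,CKNS24}.

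\medskip

These equivalences only involve complex Lagrangians. Microsheaves exist along real Lagrangians as well, and one needs these to describe Fukaya categories \cite{GPS24}. It is predicted in \cite{Ka05,KW07,GW09} that they too are modules over the quantization. More precisely, a holomorphic symplectic manifold should carry a canonical coisotropic brane, supported everywhere, whose endomorphisms form the quantization. Taking morphisms into this brane should identify the branes of the underlying real symplectic manifold with modules. The first difficulty is to define these morphisms. We refer to \cite{CLLSY26} for the state of this question and a construction on torus fibrations, and to \cite{LYY26} for a perturbative model of the endomorphisms.

The second difficulty is to find the right class of modules, since a coherent $\E_X$-module has complex analytic support. Sato, Kashiwara and Kawai observed that the equations of infinite order satisfied by theta functions have a real Lagrangian characteristic variety. They called such systems $\R$-holonomic, and proved that an $\R$-holonomic complex of $\mathcal{D}^\infty_X$-modules has $\R$-constructible solutions \cite{SKK84} (see also \cite{Kp26}). We use the same condition for complexes over $\ER$, where it makes sense on any complex contact manifold.

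\medskip

Our construction has three steps. Prosmans and Schneiders showed that $\mathcal{D}_X^\infty$ is the derived ring of continuous endomorphisms of $\O_X$, and deduced a reconstruction theorem for perfect complexes \cite{PS00}. We first prove a microlocal form of their result. To stay within the theory of sheaves of modules, we replace $\O_X$ by the sheaf $\OH_X$ of holomorphic functions with values in a Hilbert space $\HH$, and continuity by linearity over the ring $A$ of bounded operators on $\HH$. We obtain
$$
\mu hom_A(\OH_X,\OH_X)\simeq \ER_X .
$$
Since the right hand side lies in degree $0$, the sheaves $\OH_X$ can be glued without higher homotopies. The resulting microsheaf $\OH_\X$ is the coisotropic brane.

In the second step we show that a constructible sheaf is locally obtained from $\OH_X$ by finitely many cones. We write it as a direct image, by the inversion formula which underlies the Laplace transform of \cite{KS97}. We compute this direct image with germs of cochains satisfying a growth condition in an auxiliary variable. Acyclic resolutions by such germs occur, for differential forms, in \cite{G11}. Here the variable is discrete, and the direct image consists of sheaves of exponential series. These are solution sheaves of equations of infinite order.

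The third step is the converse: a microsheaf obtained from $\OH_X$ by finitely many cones is constructible as soon as its support lies in a subanalytic isotropic set. This is an argument of Cartan--Serre type, carried out with functors which only depend on a neighborhood of one covector.

Let $S$ be the quotient of the symplectization of $\X$ by $\R_{>0}$. It is a real contact manifold, and Kashiwara's algebroid extends to an algebroid $\ER_\X$ on $S$. The following result is Theorem~\ref{thm:main}.

\begin{theorem}
Let $\X$ be a complex contact manifold. For a canonical choice of Maslov datum on $S$, the functor $F\mapsto \hom(F\otimes\HH,\OH_\X)$ is an equivalence of sheaves of stable categories
$$
\{\R\text{-constructible microsheaves}\}^{op}\isoto
\{\R\text{-holonomic complexes of $\ER_\X$-modules}\}.
$$
It preserves supports, and in a chart it is given by $\mu hom(F,\O_X)$, up to a shift.
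\end{theorem}

Thus the prediction holds for contact manifolds, with microsheaves as the model for branes. This covers the exact real analytic Lagrangians of an exact holomorphic symplectic manifold (Remark~\ref{rem:symplectic}). We do not treat the non-exact case.

\section{Notations}
We follow \cite{KS90} for sheaves. Derived categories are understood as stable $\infty$-categories. The \emph{hull} of an object is the smallest strictly full subcategory which contains it and is stable by shifts and cones. We write $L(E,E')$ for the space of continuous linear maps.

We identify subsets of the cosphere bundle $S^*X$ with conic subsets of $T^*X$ minus the zero section. If $X$ is complex, we identify $T^*X$ with the cotangent bundle of the underlying real manifold. The words isotropic, Lagrangian and Legendrian refer to this real structure. If $X$ has complex dimension $n$, and $\Delta$ is the diagonal of $X\times X$, then
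$$
\ER_X=\mu_\Delta(\O^{(0,n)}_{X\times X})[n].
$$
By \cite{SKK73} this complex is concentrated in degree $0$. We view it as a sheaf of rings on $S^*X$. Its center is $\C$, since a section commuting with all the $x_j$ and $\partial_j$ is locally constant.

Let $\X$ and $S$ be as in the introduction. The algebroid of \cite{K96} is glued from rings $\E_X$ by quantized contact transformations and inner automorphisms. These extend to $\ER_X$ and define the algebroid $\ER_\X$ on $S$.

\begin{definition}
A complex of $\ER_\X$-modules is \emph{perfect} if it is locally quasi-isomorphic to a bounded complex of free modules of finite rank. It is \emph{$\R$-holonomic} if moreover its support is locally contained in a closed subanalytic isotropic subset of $S$.
\end{definition}

\section{Microsheaves}
This section introduces our coefficients and collects the facts on microsheaves used later.

\subsection{Coefficients}
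We fix a separable Hilbert space $\HH$ of infinite dimension and put $A=L(\HH,\HH)$. We regard $A$ as an abstract ring. For a separable Hilbert space $E$ we have the left $A$-module $P(E)=L(E,\HH)$. We have $P(\HH)=A$, and the separable Hilbert spaces are the direct summands of $\HH\simeq\HH^k$. Hence $P$ is an anti-equivalence from these spaces, with bounded operators, to the finitely generated projective $A$-modules. The Hilbert tensor product therefore makes $\DC(A)$ a compactly generated symmetric monoidal stable category, with unit $P(\C)=\HH$.

Let $e\in A$ be a projector of rank one, so that $\HH\simeq Ae$ and $eAe=\C$. The functor $F\mapsto F\otimes\HH$, from sheaves of vector spaces to sheaves of $A$-modules, has the exact right adjoint $G\mapsto eG$, and $e(F\otimes\HH)\simeq F$. The microsupport of a complex of sheaves of $A$-modules is that of the underlying complex of vector spaces. Neither of the two functors enlarges it.

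\subsection{Microsheaves on contact manifolds}
\label{sec:microsheaves}
Let $k$ be $\C$ or $A$. For $\Omega\subset S^*X$ open, $\DC(k_X;\Omega)$ is the quotient of $\DC(k_X)$ by the complexes whose microsupport avoids $\Omega$. The associated sheaf of categories is $\mu sh(k)$, and its stalk at $p$ is $\DC(k_X;p)$. Its sheaves of morphisms are
$$
\hom(F,G)=\mu hom_k(F,G)=\mu_\Delta\Rhom_k(q_2^{-1}F,q_1^!G),
$$
where $q_1,q_2$ are the projections of $X\times X$ (\cite{KS90}, Theorem~6.1.2, and \cite{NS20}). All the objects that we consider are locally represented by bounded complexes. By adjunction we have
\begin{equation}
\label{eq:adjunction}
\mu hom_A(F\otimes\HH,G)\simeq\mu hom(F,eG).
\end{equation}
In particular $\cdot\otimes\HH\cl\mu sh(\C)\to\mu sh(A)$ is fully faithful.

A germ of contact transformation is quantized by a kernel $K$ with coefficients in $\C$, simple along its graph and unique up to a shift (\cite{KS90}, Chapter~7). Composition with $K$ is an equivalence on microsheaves, for both choices of $k$.

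By \cite{NS20}, Theorem~1.1, a real contact manifold with a Maslov datum carries a sheaf of categories of microsheaves, for any compactly generated symmetric monoidal stable category of coefficients. The manifold $S$ has a Maslov datum for $\DC(\C)$ by \cite{CKNS22}, and this induces one for $\DC(A)$. We obtain $\mu sh(\C)\to\mu sh(A)$ on $S$. In a chart this is the functor above, and the changes of charts are given by kernels $K$ as above \cite{CKNS24}. A Maslov datum can be twisted by any torsor under the Picard groupoid $\mathrm{Pic}$ of graded complex lines. This twists the microsheaves by the same torsor.

\subsection{Constructible microsheaves}
A section of $\mu sh(\C)$ is \emph{$\R$-constructible} if it is locally represented, in a chart, by an object of $\DC^b_{\R-c}(\C_X)$.

Let $F\in\DC^b(k_X)$, and assume that $\Lambda=\MS(F)$ is contained near $p\in S^*X$ in a closed subanalytic isotropic set. By the involutivity theorem, $\Lambda$ is itself subanalytic and Lagrangian near $p$ (\cite{KS90}, Theorem~6.5.4 and Proposition~8.3.13). On a dense open subset $\Lambda^\circ$ it is locally the conormal bundle of a submanifold $M$. At a point $p'\in\Lambda^\circ$ we have
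\begin{equation}
\label{eq:microstalk}
F\simeq E_M\quad\text{in }\DC(k_X;p')
\end{equation}
for some $E\in\DC^b(k)$, the \emph{microstalk} (\cite{KS90}, Proposition~6.6.1). Up to a shift, the microstalk is defined at all smooth points of $\Lambda$, is locally constant, and is invariant by contact transformations (\cite{KS90}, \S7.5). The next criterion is standard. It also shows that constructibility does not depend on the chart.

\begin{lemma}
\label{lem:criterion}
In this situation let $k=\C$. If the microstalks along $\Lambda^\circ$ are finite dimensional, then $F$ is isomorphic in $\DC(\C_X;p)$ to an $\R$-constructible complex.
\end{lemma}
\begin{proof}
Let $m=\dim_\R X$. In $S^*X$ the tangent cone of $\Lambda$ at $p$ has dimension at most $m-1$. The contact hyperplane has dimension $2m-2$, and the symplectic group is transitive on its lines. Hence a generic Lagrangian subspace of this hyperplane meets the cone only at $0$. A real analytic contact transformation sends this subspace to the tangent space of a fiber of $S^*X$. This transformation and its inverse are composites of transformations whose kernel is the constant sheaf on a compact subanalytic piece of a hypersurface. Such kernels preserve constructibility. So we may assume that $p$ is isolated in $\Lambda\cap S^*_{x_0}X$, where $x_0$ is its base point.

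By the refined cut-off lemma (\cite{KS90}, Proposition~6.1.4) we may then assume that, near $x_0$, the whole microsupport of $F$ lies in the union of the zero section and of the part of $\Lambda$ near $p$. Thus $F$ is weakly constructible. We replace $F$ by the cone of the morphism from the constant sheaf with stalk $F_{x_0}$ to $F$. Now $\rsect(B;F)=0$ for a small ball $B$ centered at $x_0$.

Let $y\in B$, and let $B'\Subset B$ be a small ball centered at $y$, so that $\rsect(B';F)\simeq F_y$. For generic radii both spheres are non-characteristic. We choose a smooth function $\varphi$ on $\overline B\setminus B'$, without critical points, which has these spheres as level sets. After a perturbation in the interior, the graph of $d\varphi$ meets $\MS(F)$ transversally, in finitely many smooth points. By Morse theory (\cite{KS90}, \S5.4 and \S7.5) the cone of $\rsect(B;F)\to\rsect(B';F)$ is a finite extension of shifted microstalks. Hence $F_y$ is finite dimensional.
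\end{proof}

\section{Holomorphic functions with Hilbert values}
Here $X$ and $Y$ are complex manifolds of dimension $n$. We let $\OH_X$ be the sheaf of holomorphic functions with values in $\HH$. It is a sheaf of $A$-modules, and $e\OH_X\simeq\O_X$. The completed tensor product by a Fr\'echet space preserves exact sequences of nuclear Fr\'echet spaces. Applying this to the Dolbeault complex, we see that $\OH_X$ has no higher cohomology on Stein open sets.

\subsection{Kernels}
Integration of Dolbeault forms along $Y$ gives an $A$-linear morphism
\begin{equation}
\label{eq:integration}
\O^{(0,n)}_{X\times Y}[n]\circ\OH_Y
=Rq_{1!}(\O^{(0,n)}_{X\times Y}[n]\otimes q_2^{-1}\OH_Y)\to\OH_X .
\end{equation}
The following is a version of the kernel theorem of \cite{PS00}.

\begin{proposition}
\label{prop:kernel}
The morphism adjoint to \eqref{eq:integration} is an isomorphism
$$
\O^{(0,n)}_{X\times Y}[n]\isoto\Rhom_A(q_2^{-1}\OH_Y,q_1^!\OH_X).
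$$
\end{proposition}
\begin{proof}
We compare the sections over $U\times V$, where $U$ and $V$ are polydiscs. By Verdier duality the right hand side gives $\RHom_A(\rsect_c(V;\OH_Y),\OH_X(U))$.

Let $N$ be the space of holomorphic $n$-forms on $V$. We compute $\rsect_c(V;\OH_Y)$ with the Dolbeault complex of $\HH$-valued currents. This amounts to applying $L(\cdot,\HH)$ to the resolution of $N$ by smooth forms on $V$. The functor $L(\cdot,\HH)$ is exact on nuclear Fr\'echet spaces: their topology is given by Hilbert seminorms, so maps to $\HH$ extend from closed subspaces. Hence $\rsect_c(V;\OH_Y)\simeq L(N,\HH)[-n]$.

We exhaust $V$ by relatively compact concentric polydiscs $V_j$, and let $E_j$ be the Hilbert space of square integrable holomorphic $n$-forms on $V_j$. Then $L(N,\HH)=\varinjlim P(E_j)$. For a separable Hilbert space $E$ the natural map
$$
\O(U;E)\to\Hom_A(P(E),\OH_X(U))
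$$
is bijective, because this is clear for $E=\HH$. Since the $P(E_j)$ are projective, our complex is $R\varprojlim\O(U;E_j)[n]$. This projective system consists of Fr\'echet spaces in which polynomials are dense. By the Mittag-Leffler theorem its derived limit is $\O(U;N)=\O^{(0,n)}(U\times V)$. Under these identifications a form on $U\times V$ acts by pairing with compactly supported currents on $V$, which is \eqref{eq:integration}.
\end{proof}

\subsection{Endomorphisms and contact transformations}
We use the construction of \cite{KS90}, \S11.4. Let $K$ quantize a germ of complex contact transformation from $S^*Y$ to $S^*X$. A germ $s$ of $H^0\mu hom(K,\O^{(0,n)}_{X\times Y}[n])$ is represented by a morphism $K'\to\O^{(0,n)}_{X\times Y}[n]$, where $K'$ is microlocally isomorphic to $K$ and cut off as in \cite{KS90}, \S7.3. It defines a germ of morphism of microsheaves
$$
\alpha(s)\cl K\circ\OH_Y\simeq K'\circ\OH_Y\to\O^{(0,n)}_{X\times Y}[n]\circ\OH_Y\to\OH_X .
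$$
This morphism is $A$-linear, since the kernels have scalar coefficients. The convolution $s\circ s'$ of two such germs is defined in the same way, by integration over the middle factor. As in the scalar case, Fubini's theorem gives
\begin{equation}
\label{eq:fubini}
\alpha(s\circ s')=\alpha(s)\,(K\circ\alpha(s')).
\end{equation}

\begin{proposition}
\label{prop:end}
We have $\mu hom_A(\OH_X,\OH_X)\simeq\ER_X$. In degree $0$ this is an isomorphism of rings.
\end{proposition}
\begin{proof}
We apply $\mu_\Delta$ to Proposition~\ref{prop:kernel}, with $Y=X$. In degree $0$ we obtain the map $\alpha$ for $K=\C_\Delta$, which is multiplicative by \eqref{eq:fubini}.
\end{proof}

\begin{proposition}
\label{prop:contact}
Let $\chi$ be a germ of complex contact transformation, $K$ a kernel quantizing it, and $\phi\cl\ER_Y\isoto\ER_X$ the extension of a quantized contact transformation over $\chi$. There are an integer $d$ and an isomorphism of germs $u\cl K\circ\OH_Y[d]\isoto\OH_X$ in $\mu sh(A)$ such that $u\,(K\circ Q)=\phi(Q)\,u$ for all $Q\in\ER_Y$.
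\end{proposition}
\begin{proof}
Two choices of $\phi$ differ locally by conjugation by an invertible operator of complex order \cite{K96}, which is a unit of $\ER_X$. So it is enough to treat one choice. Writing $\chi$ as a composite, we may assume that its graph is given by the conormal bundle of a complex hypersurface $Z\subset X\times Y$. Up to a shift, $K=\C_Z[n-1]$.

Then $\mu hom(K,\O^{(0,n)}_{X\times Y}[n])$ is the sheaf of holomorphic microfunctions along $Z$, with values in $n$-forms on $Y$. Let $s$ be a non-degenerate section. By \cite{SKK73} (see \cite{KS90}, Theorem~11.4.9), $s$ has a two-sided inverse for convolution, and the relation $s\circ Q=\phi(Q)\circ s$ defines a quantized contact transformation. By \eqref{eq:fubini}, $u=\alpha(s)$ has the required properties.
\end{proof}

\section{Resolution by exponential series}
Throughout this section $X=\C^n$ and $\langle\lambda,x\rangle=\sum\lambda_jx_j$. We let $\sht$ be the hull of $\OH_X$ in $\DC(A_X)$. It contains the constant sheaf $\HH_X$, by the holomorphic Poincar\'e lemma. Our aim is the following proposition, whose proof is completed at the end of the section.

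\begin{proposition}
\label{prop:resolution}
If $F\in\DC^b_{\R-c}(\C_X)$ has compact support, then $F\otimes\HH\in\sht$.
\end{proposition}

\subsection{Exponential series}
Let $I$ be a countable set. We consider $\lambda_i\in\C^n\setminus\{0\}$ and $w_i\in\R$, for $i\in I$, with $|\lambda_i|\to\infty$. We let $\shs(\lambda,w)$ be the subsheaf of the constant sheaf $(\HH^I)_X$ whose stalk at $x$ consists of the families $c$ such that
\begin{equation}
\label{eq:series}
\limsup_{i}\ \frac{\log\|c_i\|+\Re\langle\lambda_i,x\rangle-w_i}{|\lambda_i|}<0 .
\end{equation}
This condition is open in $x$. Rescaling the $c_i$ shows that the isomorphism class of $\shs(\lambda,w)$ does not depend on $w$. The sheaf is unchanged if the $\lambda_i$ are modified by $o(|\lambda_i|)$.

We put $\zeta_\nu=\nu^2e^{\sqrt{-1}\,\nu}$ and $Z=\{\zeta_\nu;\ \nu\geq1\}$. We write $\shs_0$ for the sheaf given by $I=Z^n$, $\lambda_i=i$ and $w=0$. The next lemma is a special case of the classical theory of equations of infinite order with constant coefficients.

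\begin{lemma}
\label{lem:koszul}
The sheaf $\shs_0$ belongs to $\sht$.
\end{lemma}
\begin{proof}
Let $g(\xi)=\prod_\nu(1-\xi/\zeta_\nu)$, and let $g_\nu$ be the same product without its $\nu$-th factor. The product formula for the sine gives
$$
|g(\xi)|,\ |g_\nu(\xi)|\leq e^{\pi\sqrt{|\xi|}},
\qquad
|g_\nu(\zeta_\nu)|\geq\prod_{\mu\neq\nu}|1-\nu^2/\mu^2|=1/2 .
$$
In particular $g(\partial)$ is a differential operator of infinite order. Let $D=\{|x|<r\}\subset\C$. Let $S(D)$ be the Fr\'echet space of scalar sequences with $\sum|c_\nu|e^{\rho\nu^2}<\infty$ for all $\rho<r$. We claim that
\begin{equation}
\label{eq:disc}
0\to S(D)\to\O(D)\xrightarrow{g(\partial)}\O(D)\to0
\end{equation}
is exact, where the first map sends $c$ to $\sum c_\nu e^{\zeta_\nu x}$.

By the closed range theorem it is enough to check the transposed sequence. The dual of $\O(D)$ is the space of entire functions of exponential type $<r$. The transposed maps are multiplication by $g$, which is injective, and restriction to $Z$. If $f$ vanishes on $Z$, then $f/g$ is entire and has the same type as $f$, because $g$ has order $1/2$ (\cite{L64}, Chapter~I). Finally, let $|a_\nu|\leq Ce^{\rho\nu^2}$ and $0<\rho<\rho'<r$. The series
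$$
f(\xi)=\sum_\nu a_\nu\,\frac{g_\nu(\xi)}{g_\nu(\zeta_\nu)}\,
\exp\big(\rho'e^{-\sqrt{-1}\,\nu}(\xi-\zeta_\nu)\big)
$$
has type at most $\rho'$ and satisfies $f(\zeta_\nu)=a_\nu$. This proves the claim.

We translate \eqref{eq:disc} and take the completed tensor product of $n$ such sequences and of $\HH$. Consider the Koszul complex of $g(\partial_1),\dots,g(\partial_n)$ acting on $\OH_X$. We find that its sections over the polydisc of center $x$ and radius $r$ have cohomology only in degree $0$. This cohomology is the space of $c\in\HH^{Z^n}$ with
$$
\sum_{\lambda\in Z^n}\|c_\lambda\|\exp\Big(\Re\langle\lambda,x\rangle+\rho\sum_j|\lambda_j|\Big)<\infty
\qquad\text{for all }\rho<r.
$$
The union of these spaces over $r>0$ is the stalk of $\shs_0$ at $x$. Hence the Koszul complex is a resolution of $\shs_0$.
\end{proof}

\subsection{Cochains with growth conditions}
Let $Y$ be a compact polyhedron. Let $\theta\cl Y\to\C^n$ and $b\cl Y\to\R$ be continuous, with $|\theta|=1$. We put
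$$
\psi(x,y)=b(y)-\Re\langle\theta(y),x\rangle,
\qquad W=\{\psi>0\}\subset X\times Y,
$$
and we let $q\cl X\times Y\to X$ be the projection. We will construct a $q_*$-acyclic resolution of $\HH_W$.

Let $Y_l$ be the $l$-th barycentric subdivision of $Y$, with orientations chosen on its simplices. Subdivision embeds the complex of chains $C_\bullet(Y_l)$ in $C_\bullet(Y_{l+1})$. A \emph{star} of level $j$ is the closed star $N$ of a vertex $v$ of $Y_j$. For $l\geq j$ it is a contractible subcomplex $N_l$ of $Y_l$. Every point has a basis of neighborhoods made of stars. Each inclusion $C_\bullet(N_l)\subset C_\bullet(N_{l+1})$ is a quasi-isomorphism of complexes of vector spaces, so it has a contractible complement. Hence $\bigcup_lC_\bullet(N_l)$ has a homotopy $h_N$, from the identity to the projection on $\C v$, which preserves each $C_\bullet(N_l)$.

We choose a strictly increasing sequence of integers $M_l$ which bounds the number of simplices of $Y_l$ and the $\ell^1$-norms of the operators $h_N$ on $C_\bullet(N_l)$, for all stars of level at most $l$. For $k\geq M_0$ we let $l(k)$ be the largest $l$ with $M_l\leq k$, and we put $r_k=k^6$. Let $I$ be the set of pairs $i=(k,\sigma)$, where $\sigma$ is a simplex of $Y_{l(k)}$. We write $r_i=r_k$ and let $y_i$ be the barycenter of $\sigma$. Then
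$$
\HH^I=\prod_{k\geq M_0}C^\bullet(Y_{l(k)};\HH).
$$
This graded module has two commuting endomorphisms: the coboundary $d$, and the shift $\tau$, for which $(\tau c)_k$ is the restriction of $c_{k+1}$ to $C_\bullet(Y_{l(k)})$.

For $c\in\HH^I$ and $y\in Y$ we put
$$
\gamma_y(c)=\limsup_{i\to\infty,\ y_i\to y}\ r_i^{-1}\log\|c_i\| .
$$
This is upper semicontinuous in $y$. We call $c$ \emph{negligible} at $y$ if $c_i=0$ for all but finitely many of the $i$ with $y_i$ in some neighborhood of $y$.

\begin{definition}
We let $\shg$ be the subquotient of the constant sheaf $(\HH^I)_{X\times Y}$ whose stalk at $(x,y)$ is
$$
\{c;\ \gamma_y(c)<\psi(x,y)\}\big/\{c;\ c\text{ is negligible at }y\}.
$$
\end{definition}

Both conditions are open, so this defines a sheaf. The coordinate of index $i=(k,\sigma)$ of $dc$ or $\tau c$ is a sum of at most $k+1$ terms $\pm c_{i'}$. As $i\to\infty$, the distance from $y_{i'}$ to $y_i$ tends to $0$ and $r_{i'}/r_i$ tends to $1$. Hence $d$ and $\tau$ act on $\shg$. We let $\shc$ be the total complex of $1-\tau\cl\shg\to\shg$. An element of $\HH$ gives a constant sequence of constant $0$-cochains, for which $\gamma_y\leq0$. This defines a morphism $\HH_W\to\shc$.

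\begin{lemma}
\label{lem:poincare}
The morphism $\HH_W\to\shc$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
We fix $(x,y)$ and put $a=\psi(x,y)$. For a star $N$ which is a neighborhood of $y$, and for $k_0$ large, let $G(N,k_0)$ be the complex of sequences $c_k\in C^\bullet(N_{l(k)};\HH)$, $k\geq k_0$, such that
$$
\limsup_k\ r_k^{-1}\log\|c_k\|_\infty<a .
$$
The stalk of $\shg$ at $(x,y)$ is the inductive limit of the $G(N,k_0)$. The transpose of $h_N$ commutes with $\tau$ and has norm at most $k$ on the $k$-th term. So it acts on $G(N,k_0)$, and we may replace this complex by its subspace $G(k_0)$ of sequences of constant $0$-cochains.

Now $G(k_0)$ is a space of sequences in $\HH$, and $1-\tau$ sends $(c_k)$ to $(c_k-c_{k+1})$. If $a\leq0$ this map is bijective, with inverse $(c_k)\mapsto(\sum_{j\geq k}c_j)$. If $a>0$ its kernel is $\HH$, and it has the right inverse $(c_k)\mapsto(-\sum_{k_0\leq j<k}c_j)$.
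\end{proof}

\begin{lemma}
\label{lem:image}
We have $Rq_*\HH_W\in\sht$.
\end{lemma}
\begin{proof}
Since $q$ is proper, the stalk of $Rq_*\shg$ at $x$ is $\rsect(Y;\shg|_{\{x\}\times Y})$. Continuous functions on $Y$ act on this restriction by $(fc)_i=f(y_i)c_i$. So it is acyclic, and a partition of unity shows that each global section comes from some $c\in\HH^I$. We put $\lambda_i=r_i\theta(y_i)$, $w_i=r_ib(y_i)$ and $\shs=\shs(\lambda,w)$. By compactness of $Y$, the inequality $\gamma_y(c)<\psi(x,y)$ holds for all $y$ if and only if \eqref{eq:series} holds. Likewise $c$ is negligible everywhere if and only if it lies in the module $\HH^{(I)}$ of families with finite support. Hence $Rq_*\shg\simeq\shs/\HH^{(I)}$.

On $\HH^{(I)}$ the shift $\tau$ is locally nilpotent, so $1-\tau$ is bijective. By Lemma~\ref{lem:poincare}, $Rq_*\HH_W$ is therefore the total complex of $1-\tau\cl\shs\to\shs$. It is a finite extension of shifts of the complexes
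\begin{equation}
\label{eq:twoterms}
1-\tau\cl\shs^j\to\shs^j,
\end{equation}
where $\shs^j$ is the part of $\shs$ indexed by the simplices of dimension $j$.

We enumerate $I$ by increasing $k$, and assign to each $i$ a point $\lambda'_i\in Z^n$ nearest to $\lambda_i$ among those not yet used. When we reach $i=(k,\sigma)$, at most $k^2$ points have been used. On the other hand, fix $\delta>0$. Since the integers are equidistributed modulo $2\pi$, there is $c_\delta>0$ with the following property: for $r$ large, each disc of radius $\delta r$ centered in $\{|\xi|\leq r\}$ contains at least $c_\delta\sqrt r$ points of $Z$. As $\sqrt{r_k}=k^3$, it follows that $\lambda'_i-\lambda_i=o(r_i)$.

Thus $\shs^j$ is isomorphic to a direct summand of $\shs_0$. We add to \eqref{eq:twoterms} the identity of a complementary summand. This gives a quasi-isomorphic complex of the form $\shs_0\to\shs_0$, which lies in $\sht$ by Lemma~\ref{lem:koszul}.
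\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:resolution}]
By the triangulation theorem we may assume $F=\C_T$, where $T\subset X$ is homeomorphic to a closed simplex. We apply Lemma~\ref{lem:image} with
$$
Y=T\times\{|\theta|=1\},\qquad\psi(x,(z,\theta))=\Re\langle\theta,z-x\rangle .
$$
The image of $W$ in $X\times T$ is $W'=\{x\neq z\}$, and $W\to W'$ is an oriented bundle of open hemispheres. Hence $Rq_*\HH_W\simeq Rq'_*\HH_{W'}[1-2n]$, where $q'\cl X\times T\to X$ is the projection. We conclude by the distinguished triangle $Rq'_*\HH_{W'}\to\HH_X\to\HH_T\xrightarrow{+1}$.
\end{proof}

\section{Finiteness}
We now prove a microlocal converse to Proposition~\ref{prop:resolution}. We begin with a form of the Cartan--Serre argument adapted to the ring $A$.

\subsection{Compact diagrams}
Let $\overline A$ be the quotient of $A$ by the compact operators. A \emph{diagram} is a functor $t\mapsto M_t$ from the ordered set $[0,1]$ to $\DC(A)$.

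\begin{definition}
A diagram is \emph{compact} if, for all $s<t$, the morphism $M_s\to M_t$ factors through a bounded complex of finitely generated projective modules, and its image by $\overline A\otimes^L_A\cdot$ is zero.
\end{definition}

\begin{lemma}
\label{lem:compact}
(i) Compact diagrams are stable by shifts and cones.

(ii) Let $U_t\subset\C^n$ be convex open sets with $U_t\Subset U_s$ for $s<t$. Then the diagram $\rsect(U_t;\OH_{\C^n})$ is compact.

(iii) If the constant diagram with value $E$ is compact, then $E\simeq E_0\otimes\HH$ for a finite dimensional complex of vector spaces $E_0$.
\end{lemma}
\begin{proof}
(i) Let $f\cl M\to N$ be a morphism of compact diagrams, and let $s<u<t$. We choose factorizations $M_s\to P'\to M_u$ and $N_u\to P''\to N_t$ as in the definition. The morphism of arrows $f_s\to f_t$ factors through the composite arrow $P'\to M_u\to N_u\to P''$. Hence the morphism of cones factors through the cone of $P'\to P''$. After tensoring with $\overline A$, the same argument applies with $P'=P''=0$.

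(ii) We choose open sets $U_t\Subset U''\Subset U'\Subset U_s$. Let $E'$ and $E''$ be the duals of the Bergman spaces of $U'$ and $U''$. The restriction map factors as
$$
\OH(U_s)\to P(E')\to P(E'')\to\OH(U_t),
$$
where the last arrow is evaluation on the Dirac masses. The middle arrow is induced by a compact operator $E''\to E'$, so it vanishes over $\overline A$.

(iii) The complex $E$ is a direct summand of a bounded complex of finitely generated projective modules, hence is isomorphic to such a complex. So $E\simeq P(E_\bullet)$, where $E_\bullet$ is a bounded complex of Hilbert spaces. Moreover $\overline A\otimes_AP(E_\bullet)$ is acyclic, hence contractible. Lifting a contraction, we obtain an operator $h$ on $E_\bullet$ such that $dh+hd-1$ is compact. Then $dh+hd$ is a Fredholm operator on the space of cycles, with image in the boundaries. Hence the boundaries are closed and of finite codimension in the cycles. By orthogonal decomposition, $E_\bullet$ is homotopy equivalent to its homology, which is finite dimensional.
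\end{proof}

\subsection{Microstalks}
\begin{lemma}
\label{lem:finite}
Let $M$ be a real submanifold of a complex manifold $X$, let $p\in S^*X$ be conormal to $M$, and let $E\in\DC^b(A)$. If $E_M$ lies in the hull of $\OH_X$ in $\DC(A_X;p)$, then $E\simeq E_0\otimes\HH$ with $E_0$ finite dimensional.
\end{lemma}
\begin{proof}
We may assume that $X$ is a ball centered at $0\in\C^n$, that $M$ is closed in $X$, and that $p=(0;d\ell)$, where $\ell$ is a real linear form. After shrinking $X$, we have $|\ell|\leq c|x|^2$ on $M$ for some $c>0$. We may also assume that $E_M$ lies in the hull of $\OH_X$ in $\DC(A_X;\Omega)$, where $\Omega=X\times\Gamma$ and $\Gamma\not\ni0$ is an open convex cone containing $d\ell$. For $t\in[0,1]$ we consider the balls
$$
U_t=\{\ell+2c|x|^2<(2-t)\varepsilon\},
\qquad
V_t=\{\ell+c|x|^2<-(1+t)\varepsilon\}.
$$
We take $c$ large and then $\varepsilon>0$ small, so that $U_0\Subset X$. On $\Sigma_t=U_t\setminus V_t$ we have $c|x|^2<3\varepsilon$. So, for $\varepsilon$ small, the differentials of both defining functions lie in $\Gamma$ along $\overline{\Sigma_t}$. It follows that $\MS(\C_{\Sigma_t})\subset X\times(\Gamma\cup\{0\})$.

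For $G\in\DC(A_X)$ we let $m(G)$ be the diagram of the fibers of
$$
\rsect(U_t;G)\to\rsect(U_t\cap V_t;G).
$$
Thus $m_t(G)=\rsect(X;G')$, where $G'=\Rhom(\C_{\Sigma_t},G)$ has compact support. Assume that $\MS(G)$ avoids $\Omega$. Then $\MS(G')\subset\MS(G)-\MS(\C_{\Sigma_t})$, by \cite{KS90}, Proposition~5.4.14. Since $\Gamma$ is convex, this set does not meet the graph of $d\ell$. The microlocal Morse lemma (\cite{KS90}, Corollary~5.4.19) gives $m_t(G)=0$. Hence $m$ factors through $\DC(A_X;\Omega)$.

By Lemma~\ref{lem:compact} (i) and (ii), the diagram $m(\OH_X)$ is compact. By (i) again, so is $m(E_M)$. Now $M\cap V_t$ is empty. The function $\ell+2c|x|^2$ is at least $c|x|^2$ on $M$, so it has a non-degenerate minimum at $0$, and $M\cap U_t$ is diffeomorphic to a ball for $\varepsilon$ small. Hence $m(E_M)$ is the constant diagram with value $E$, and Lemma~\ref{lem:compact} (iii) applies.
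\end{proof}

\begin{proposition}
\label{prop:finite}
Let $G$ lie in the hull of $\OH_X$ in $\DC(A_X;p)$. Assume that $\MS(G)$ is contained near $p$ in a closed subanalytic isotropic set. Then $G\simeq F\otimes\HH$ in $\DC(A_X;p)$, with $F$ an $\R$-constructible complex.
\end{proposition}
\begin{proof}
We work near $p$ and put $\Lambda=\MS(G)$. By \eqref{eq:microstalk} and Lemma~\ref{lem:finite}, at each point of $\Lambda^\circ$ the germ of $G$ has the form $(E_0)_M\otimes\HH$, with $E_0$ finite dimensional. Hence the microsupport of the cone of $(eG)\otimes\HH\to G$ lies in $\Lambda\setminus\Lambda^\circ$. This microsupport is subanalytic and Lagrangian, and nowhere dense in $\Lambda$, so it is empty. Thus $G\simeq(eG)\otimes\HH$. The microstalks of $eG$ are the complexes $E_0$, and we conclude by Lemma~\ref{lem:criterion}.
\end{proof}

\section{$\R$-holonomic complexes}
We return to a complex contact manifold $\X$ and its circle bundle $S$. A \emph{chart} now means a complex Darboux chart, together with local identifications of the microsheaves and of the algebroid with those of $S^*X$.

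We first glue the sheaves $\OH_X$. By Proposition~\ref{prop:end}, the sheaf of dg-algebras of endomorphisms of $\OH_X$ has cohomology only in degree $0$. Truncation identifies it with $\ER_X$, and identifies the two derived categories of modules (see \cite{G11}, Section~3). So $\OH_X$ is an $\ER_X$-module in $\mu sh(A)$, and $\hom(G,\OH_X)$ is an object of $\DC(\ER_X)$ for every microsheaf $G$.

\begin{proposition}
\label{prop:brane}
There are a canonical Maslov datum on $S$ and a $\C$-linear functor $\OH_\X\cl\ER_\X\to\mu sh(A)$ which, in every chart, is locally isomorphic to a shift of the $\ER_X$-module $\OH_X$.
\end{proposition}
\begin{proof}
We start with the Maslov datum of \cite{CKNS22}. For $U\subset S$ open, let $\mathfrak t(U)$ be the groupoid of $\C$-linear functors $\ER_\X|_U\to\mu sh(A)|_U$ which are locally isomorphic, in some chart, to a shift of $\OH_X$. By Proposition~\ref{prop:contact} the same then holds in every chart. By Proposition~\ref{prop:end}, $\OH_X$ has no endomorphisms of negative degree, so $\mathfrak t$ is a stack of ordinary groupoids. It is locally non-empty.

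The tensor product by graded lines is an action of $\mathrm{Pic}$ on $\mathfrak t$, and this action is locally transitive. By Proposition~\ref{prop:end} again, distinct shifts of $\OH_X$ are nowhere isomorphic. The automorphisms of the $\ER_X$-module $\OH_X$ are the central units of $\ER_X$, that is, $\C^\times$. Hence $\mathfrak t$ is a $\mathrm{Pic}$-torsor.

We twist the Maslov datum by $\mathfrak t^{-1}$. This twists $\mu sh(A)$, and with it $\mathfrak t$, by $\mathfrak t^{-1}$. The new torsor is canonically trivial, and we let $\OH_\X$ be its canonical section.
\end{proof}

\begin{remark}
We use this Maslov datum from now on. We expect that it coincides with that of \cite{CKNS22}, but we neither prove nor use this. For another datum, the results below hold with the modules twisted by the corresponding torsor.
\end{remark}

Let $\sht_\X\subset\mu sh(A)$ be the subsheaf of the objects whose germ at each point lies, in a chart, in the hull of $\OH_X$. For $G$ in $\mu sh(A)$, the composite of $\OH_\X$ with $\hom(G,\cdot)$ is a complex of $\ER_\X$-modules, which we denote by $\hom(G,\OH_\X)$.

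\begin{theorem}
\label{thm:main}
(i) The functor $\hom(\cdot,\OH_\X)$ is an equivalence from $\sht_\X^{op}$ to the sheaf of perfect complexes of $\ER_\X$-modules.

(ii) The functor $F\mapsto\hom(F\otimes\HH,\OH_\X)$ is an anti-equivalence from the sheaf of $\R$-constructible microsheaves on $S$ to the sheaf of $\R$-holonomic complexes of $\ER_\X$-modules. It preserves supports. In a chart it is given by $\mu hom(F,\O_X)$, up to a shift.
\end{theorem}
\begin{proof}
The functors are morphisms of sheaves of categories, so we may work near a point of a chart.

(i) The functor $\Psi=\hom(\cdot,\OH_X)$ is exact and sends $\OH_X$ to $\ER_X$. The morphism
$$
\hom(G,G')\to\Rhom_{\ER_X}(\Psi(G'),\Psi(G))
$$
is an isomorphism for $G'=\OH_X$, hence for all $G'$ in the hull of $\OH_X$. So $\Psi$ is fully faithful on $\sht_\X$, and its image is locally the hull of $\ER_X$. A morphism from a bounded complex of free modules of finite rank is locally a morphism of complexes. Hence this hull is locally the category of perfect complexes.

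(ii) The functor $\cdot\otimes\HH$ is fully faithful by \eqref{eq:adjunction}. A germ of constructible microsheaf is represented by a constructible complex on $\C^n$ with compact support. So its image lies in $\sht_\X$, by Proposition~\ref{prop:resolution}, and its support is subanalytic and isotropic. Conversely, by Proposition~\ref{prop:finite}, every object of $\sht_\X$ supported in a closed subanalytic isotropic set is locally of this form. A fully faithful morphism of sheaves of categories preserves supports, so the equivalence follows from (i). The last assertion is \eqref{eq:adjunction}, with $e\OH_X\simeq\O_X$.
\end{proof}

\begin{corollary}
\label{cor:final}
(i) If $\mathcal M$ and $\mathcal N$ are $\R$-holonomic, then $\Rhom_{\ER_\X}(\mathcal M,\mathcal N)$ is $\R$-constructible. If their supports have compact intersection, then $\RHom_{\ER_\X}(\mathcal M,\mathcal N)$ is finite dimensional.

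(ii) Let $\Lambda\subset S$ be a closed real analytic Legendrian submanifold, with a secondary Maslov datum in the sense of \cite{NS20}. The perfect complexes of $\ER_\X$-modules supported in $\Lambda$ are anti-equivalent to the complexes of sheaves on $\Lambda$ with locally constant, finite dimensional cohomology.
\end{corollary}
\begin{proof}
By the theorem, the complex in (i) is locally the $\mu hom$ of two constructible complexes, which is constructible (\cite{KS90}, \S8.4). For (ii), we use that the secondary Maslov datum identifies the microsheaves supported in $\Lambda$ with local systems on $\Lambda$ (\cite{NS20}, Theorem~1.2). Microstalks correspond to stalks, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\begin{remark}
\label{rem:symplectic}
Let $(V,\lambda)$ be an exact holomorphic symplectic manifold, and let $\X=V\times\C$, with contact form $dt+\lambda$. Then $S=V\times\C\times\{|u|=1\}$, with contact form $\Re(u(dt+\lambda))$. A closed real analytic Lagrangian submanifold $L\subset V$ with $\Re\lambda|_L=df$ gives the Legendrian
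$$
\{(v,t,1);\ v\in L,\ \Re t=-f(v)\}.
$$
Once a secondary Maslov datum is chosen, Corollary~\ref{cor:final} attaches an $\R$-holonomic complex to each local system of finite rank on $L$, and the local system can be recovered from this complex.
\end{remark}

\end{document}
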